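\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\step}[1]{\par\medskip\noindent Step #1.\ }
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title{Prescribed Unramified Cohomology Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

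\begin{document}
\maketitle

\begin{abstract}
\noindent For a finite group $G$, let $\C(G)$ be the field of invariants of its regular representation. Peyre, and then Hoshi, Kang and Yamasaki, found $p$-groups ($p$ odd) with $\Br_{\nr}(\C(G))=0$ and $H^3_{\nr}(\C(G),\Q/\Z)\ne0$. We determine which groups can occur. For every prime $p$, every $n\ge2$ and every finite abelian $p$-group $A$, there is a finite $p$-group $G$ such that $H^i_{\nr}(\C(G),\Q/\Z)$ is zero for $0<i<n$ and is isomorphic to $A$ for $i=n$. Moreover, the groups in degrees two and three can be any two finite abelian groups.
\end{abstract}

{\small\noindent\textit{Mathematics Subject Classification}. 14E08, 12G05, 19D45.\\
\textit{Keywords and phrases}. Noether's problem, unramified cohomology, norm varieties, $p$-groups.}

\section{Introduction}

A finitely generated extension of a field $k$ is rational if it is generated by algebraically independent elements. Two extensions are stably isomorphic if they become isomorphic once variables are adjoined to each. An extension is stably rational if it is stably isomorphic to $k$.

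For a finite group $G$, write $k(G)$ for the field of invariants of the regular representation of $G$ over $k$. Noether's problem is to decide when $k(G)$ is rational. Swan showed that this can fail over $\Q$, even for cyclic groups \cite{Sw}. Over $\C$, the first counter-examples were detected by the unramified Brauer group.

\begin{theorem}[Saltman \cite{Sa}, Bogomolov \cite{Bo}]
For each prime $p$, the group $\Br_{\nr}(\C(G))$ is non-zero for some $G$ of order $p^9$, and even for some $G$ of order $p^6$.
\end{theorem}

The unramified Brauer group is the case $i=2$ of the groups $H^i_{\nr}(L,\Q/\Z)$ of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. They consist of the classes with zero residue at every discrete valuation of $L$ trivial on $\C$. They depend only on the stable isomorphism class of $L$, so they vanish for $i>0$ when $L$ is stably rational. Degree three gives a new obstruction to Noether's problem.

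\begin{theorem}[{Peyre \cite{Pe2}; Hoshi, Kang and Yamasaki \cite[Theorem 1.4]{HKY1}}]\label{t1.2}
For each odd prime $p$, the conditions $\Br_{\nr}(\C(G))=0$ and $H^3_{\nr}(\C(G),\Q/\Z)\ne0$ hold for some $G$ of order $p^{12}$, and even for some $G$ of order $p^9$.
\end{theorem}

For small primes the order was lowered further with the help of a computer.

\begin{theorem}[Hoshi, Kang and Yamasaki \cite{HKY2}]\label{t1.3}
For $p=3,5,7$, the same conditions hold for some $G$ of order $p^5$.
\end{theorem}

In higher degree, Asok \cite{As} used norm varieties to construct function fields, not presented in the form $\C(G)$, with non-zero unramified cohomology mod $p$ in any degree $n$. For $p=2$ he also proved vanishing in the lower degrees.

We replace ``non-zero'' in Theorem \ref{t1.2} by ``isomorphic to a given group'', for all primes and in all degrees.

\begin{theorem}\label{main}
Let $p$ be any prime, $n\ge2$ an integer and $A$ a finite abelian $p$-group. There is a finite $p$-group $G$ such that
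\[
H^i_{\nr}(\C(G),\Q/\Z)=0\quad(0<i<n),\qquad H^n_{\nr}(\C(G),\Q/\Z)\simeq A .
\]
\end{theorem}

For the two groups that appear in Theorem \ref{t1.2}, we obtain the complete list of possibilities.

\begin{theorem}\label{pair}
Let $A_2$ and $A_3$ be abelian groups. A finite group $G$ with
\[
\Br_{\nr}(\C(G))\simeq A_2,\qquad H^3_{\nr}(\C(G),\Q/\Z)\simeq A_3
\]
exists if and only if $A_2$ and $A_3$ are finite. In that case $G$ may be taken nilpotent.
\end{theorem}

Our groups are large, and we do not lower the orders in Theorems \ref{t1.2} and \ref{t1.3}.

As in \cite{CTO}, \cite{Pe1} and \cite{As}, we make one symbol unramified by killing others. The new point is that a symbol of any degree, modulo any power of $p$, can be killed by an extension of $p$-groups which kills nothing else in that degree and creates no new class unramified over the base field. This statement and Theorem \ref{main} are proved in Section 2. Section 3 contains the proof of Theorem \ref{pair} and says what remains open.

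\section{Main results}

Throughout, $p$ is a prime, $q$ is a power of $p$, and $n\ge2$. All fields contain $\C$, and Tate twists are trivialized. Put $H^i(F)=H^i(F,\Q_p/\Z_p)$. For a $p$-group $G$ and $i>0$, the group $H^i_{\nr}(\C(G),\Q/\Z)$ is killed by $|G|$, so these coefficients suffice.

By the norm residue theorem \cite{Vo}, $H^i(F)=K^M_i(F)\otimes\Q_p/\Z_p$, and its $p$-torsion subgroup is $H^i(F,\Z/p)=K^M_i(F)/p$. We write $(a_1,\dots,a_i)_q$ for $\{a_1,\dots,a_i\}\otimes q^{-1}$, also over \'etale algebras. This symbol is alternating, because $-1$ is a $q$-th power. We represent $\mu_q$-torsors by units modulo $q$-th powers. A field is \emph{$p$-special} if its absolute Galois group is pro-$p$. We put $\kappa\{t\}=\bigcup_{p\nmid m}\kappa((t^{1/m}))$ and denote residues by $\partial$.

For a smooth $F$-variety $B$, let $H^0(B,\cH^i)\subset H^i(F(B))$ be the group of classes with no residue along the divisors of $B$. It is contravariant and homotopy invariant. For projective $B$ it equals $H^i_{\nr}(F(B)/F)$, and evaluation at points then factors through $\CH_0$; see \cite{CT} and \cite{Me}.

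\begin{defn}\label{d:lift}
Let $G\to H$ be a surjection of finite $p$-groups and $E$ an $H$-torsor over $F$. Choose a representation $W$ of $G$ on which the kernel acts faithfully, and let $W^0$ be the open set on which it acts freely. Put $Y(E,G)=(E\times W^0)/G$, and denote its function field by $F(E,G)$.
\end{defn}

By the No-Name Lemma, $F(E,G)$ is independent of $W$ up to stable isomorphism. For $H=1$ and $F=\C$ we recover $\C(G)$. Given $G_2\to G_1\to H$, we may take $F(E,G_2)=F_1(E_1,G_2)$, where $F_1=F(E,G_1)$ and $E_1$ is the tautological $G_1$-torsor.

A $K$-point of $Y=Y(E,G)$ gives a lift of $E_K$ to a $G$-torsor. Conversely, for a lift $\tilde E$, the variety $(\tilde E\times W^0)/G$ is open in an affine space and dominates $Y_K$, and its $K$-points map onto the points that give $\tilde E$. This has two consequences. First, if $E_K$ lifts, then $F(E,G)$ embeds over $F$ in a rational extension of $K$. Second, each lift has a well-defined class in
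\[
C(K):=\CH_0(\overline Y_K)\otimes\Z_{(p)},
\]
where $\overline Y$ is a smooth compactification.

Following \cite{KM}, we call $Y$ \emph{$A$-trivial} if, for every $K/F$, all lifts of $E_K$ have the same class. By the moving lemma for zero-cycles, this means that $C(K)=\Z_{(p)}$ whenever $E_K$ lifts. The property is preserved by products. It is also preserved by Weil restriction along an \'etale algebra of degree $d$: the Weil transfer of cycles \cite{Kar} turns a relation $m[y]=m[y']$ into $m^d[y]=m^d[y']$.

We shall describe groups by their torsors. A finite $H$-set $\bigsqcup H/H_j$ attaches to each $H$-torsor over $F$ an \'etale $F$-algebra $M$. Characters $H_j\to\mu_q$ attach to it a $\mu_q$-torsor over $M$. Products, inverses and norms of attached torsors are again attached.

Given surjections of $p$-groups $G_j\to H_j$, an $H$-torsor together with lifts to the $G_j$ over $M$ is the same as a torsor under a $p$-group $G$ mapping onto $H$. For a single orbit, $G$ is the pull-back of $G_j\wr\Sym(H/H_j)$ along the standard embedding $H\to H_j\wr\Sym(H/H_j)$. In general it is a fibre product of such groups. On the varieties $Y$ this operation is Weil restriction from $M$ to $F$. We use it in two ways:
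\begin{itemize}
\item to \emph{adjoin a variable over $M$}, we take $G_j=H_j\times\mu_q$;
\item to \emph{adjoin a lift over $M$} of attached torsors $(b_1,\dots,b_m)$ along a surjection $P\to\mu_q^m$, we take $G_j=H_j\times_{\mu_q^m}P$.
\end{itemize}

\begin{defn}
Let $m\ge1$. A field $F$ is \emph{$m$-local} if it is $p$-special, $\cd F\le m$, and $H^m(L,\Z/p)$ has order at most $p$ for every finite extension $L/F$.
\end{defn}

Finite extensions of $m$-local fields are $m$-local, and so are $p$-special fields with $\cd<m$. If $\kappa$ is $m$-local, then $\kappa\{t\}$ is $(m+1)$-local.

\begin{defn}\label{d:exact}
A \emph{monomial invariant of level $q$} of a $p$-group $H$ is a function on $H$-torsors of the form
\[
c(E)=\cor_{M/F}(b_1,\dots,b_n)_q\in H^n(F),
\]
where $M$ and the $b_i$ are attached to $E$ as above. Let $\Sigma$ be a set of monomial invariants. A surjection of finite $p$-groups $G\to H$ \emph{splits $\Sigma$ exactly} if the following hold for all $H$-torsors $E$ over all fields $F$.
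\begin{itemize}
\item[(E1)] If $E$ lifts to $G$, then $c(E)=0$ for all $c\in\Sigma$.
\item[(E2)] If $F$ is $n$-local and $c(E)=0$ for all $c\in\Sigma$, then $E$ lifts to $G$.
\item[(E3)] The map $H^n(F)\to H^n_{\nr}(F(E,G)/F)$ is surjective.
\end{itemize}
\end{defn}

Condition (E3) implies surjectivity in each degree $i<n$. Indeed, one multiplies a class by $\{u_1,\dots,u_{n-i}\}$ for new variables $u_j$, applies (E3) over $F(u_1,\dots,u_{n-i})$, and takes residues.

We quote two theorems on norm varieties.

\begin{theorem}\label{t:norm}
Let $s\in H^n(F,\Z/p)$ be a non-zero symbol. Let $X$ be its standard norm variety, which is smooth, projective and geometrically integral, and let $\cX$ be the \v Cech simplicial scheme of $X$. Let $K/F$ be any extension.
\begin{itemize}
\item[$(1)$] $s_K=0$ if and only if $X_K$ has a zero-cycle of degree prime to $p$ {\rm(Rost, Voevodsky; \cite[Theorem 1.21]{SJ})}.
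\item[$(2)$] The degree map is injective on $\CH_0(X_K)\otimes\Z_{(p)}$ {\rm\cite[Theorem 1.2]{KM}}.
\item[$(3)$] The kernel of $H^i(K,\Z/p)\to H^i(K(X),\Z/p)$ is zero for $i<n$, and is generated by $s_K$ for $i=n$ {\rm\cite[Theorems 1.15 and 2.1]{MS}}.
\item[$(4)$] The motivic cohomology group $H^{n+2}(\cX,\Z_{(p)}(n-1))$ is zero {\rm\cite[Theorem 1.15]{MS}}.
\end{itemize}
\end{theorem}

Part (3) also holds for $H^i(K)$, since by (1) the kernel is killed by $p$.

\begin{theorem}[Rost, Voevodsky]\label{t:chain}
Let $K$ be $p$-special, $m\ge2$ and $\sigma=(a_1,\dots,a_m)_p\ne0$.
\begin{itemize}
\item[$(1)$] If $(a_1,\dots,a_m,a)_p=0$, then $a$ is a norm from an extension of degree $p$ that splits $\sigma$.
\item[$(2)$] Let $L/K$ have degree $p$ and split $\sigma$. There are rational functions $b_2,\dots,b_m$ on an affine space over $K$, defined and non-zero at $0$ and at a $K$-point $x$, such that $\sigma=(a_1,b_2,\dots,b_m)_p$ over the function field, $b_2(0)=a_2$, and $L$ splits $(a_1,b_2(x))_p$.
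\end{itemize}
\end{theorem}

Part (1) expresses the $p$-genericity of the standard norm variety \cite[Theorem 1.21 and Section 2]{SJ}. Part (2) is the chain lemma, and is trivial for $m=2$. In the notation of \cite[Theorem 0.1]{HW}, the $b_i$ are $\gamma_2,\gamma'_2,\dots,\gamma'_{m-1}$, and $(a_1,\gamma_2)_p=(\gamma,\gamma_1')_p$. By \cite[Section 5]{SJ}, $L=K(\gamma(x)^{1/p})$ for a rational point $x$. By the moving lemma on the corresponding cyclic cover, $x$ can be taken in any dense open set. The $b_i$ arise from $(a_2,\dots,a_m)$ by moves $(u,v)\mapsto(v\Psi,u^{-1})$ with $\Psi(0)=1$ \cite[Section 3]{HW}. At $0$ these moves only permute and invert entries, and we undo this beforehand.

Call a symbol algebra $D=(d,e)_p$ of degree $p$ a \emph{factor} of $\sigma$ if $\sigma=(d,e,*,\dots,*)_p$. By (2), any splitting field of degree $p$ can be put in the first slot of $\sigma$. Applying (2) again gives:
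\begin{equation}\label{link}
\text{any two splitting fields of $\sigma$ of degree $p$ split a common factor.}
\end{equation}

The central result of this section is the following.

\begin{theorem}\label{t:key}
Every finite set of monomial invariants of a finite $p$-group $H$ is split exactly by some $G\to H$.
\end{theorem}

We first deduce Theorem \ref{main} from it, with the help of two lemmas. The first combines Merkurjev's method of towers of function fields with the duality argument familiar from Demushkin groups.

\begin{lemma}\label{l:local}
Let $m\ge1$ and let $\lambda:H^m(F)\to\Q/\Z$ be a homomorphism. There is an $m$-local field $F'\supset F$ such that the kernel of $H^m(F)\to H^m(F')$ is $\ker\lambda$.
\end{lemma}

\begin{proof}
For $m=1$, $\lambda$ is evaluation at an element of a pro-$p$ Sylow subgroup of the absolute Galois group. Take its fixed field, whose Galois group is trivial or $\Z_p$. Now let $m\ge2$.

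\step1 Since $\Q/\Z$ is injective, $\lambda$ extends to $H^m(F_1)$ whenever it kills the kernel of $H^m(F)\to H^m(F_1)$. We use three kinds of extensions of the pair $(F,\lambda)$.

(a) Finite extensions of degree prime to $p$.

(b) If $a\in F^\times$ is not a $p$-th power, adjoin variables $z_2,\dots,z_m$ and extend $\lambda$ so that it is non-zero on $(a,z_2,\dots,z_m)_p$.

(c) Let $\theta\in H^m(F,\Z/p)$ with $\lambda(\theta)=0$. Write $\theta$ as a sum of non-zero symbols $e_{j0}=(a_{j1},\dots,a_{jm})_p$. Adjoin variables $y_j$ and $z_2,\dots,z_m$, and put
\[
e_{jk}=(y_j,z_2,\dots,z_k,a_{j,k+1},\dots,a_{jm})_p\qquad(1\le k\le m).
\]
Iterated residues show that these classes are $\F_p$-independent modulo $H^m(F)$. So we may set $\lambda(e_{jk})=\lambda(e_{j0})$. The classes $e_{j,k-1}-e_{jk}$ and $\sum_je_{jm}$ are symbols in $\ker\lambda$, and their sum is $\theta$. Kill them one at a time by function fields of norm varieties. By Theorem \ref{t:norm}(3), $\lambda$ extends each time.

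Iterate (a), (b) and (c) transfinitely. We obtain a $p$-special field $F'$ such that $\lambda$ is injective on $H^m(F',\Z/p)$, hence on $H^m(F')$. Moreover, every non-zero element of $H^1(F',\Z/p)$ divides a non-zero symbol of degree $m$.

\step2 It remains to see that $F'$ is $m$-local. We may assume that it is not algebraically closed, so that $H^m(F',\Z/p)\simeq\Z/p$. If $a_0$ is not a $p$-th power, then $(a_0)_p$ divides a generator of this group, so $(a_0,\dots,a_m)_p=0$. Hence $\cd F'\le m$.

For a finite Galois module $N$ over $\F_p$, cup product gives maps $\rho_i:H^i(F',N)\to H^{m-i}(F',N^*)^*$. For $N=\F_p$, the map $\rho_0$ is bijective and $\rho_1$ is injective. Every $N$ is an iterated extension of copies of $\F_p$, so the five lemma gives the same for all $N$. For the module induced from a finite extension $L$, this says that $H^m(L,\Z/p)$ has order $p$.
\end{proof}

\begin{lemma}\label{l:res}
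Let $G\to H$ be surjective and let $E$ be an $H$-torsor on a smooth $F$-variety $B$. Let $\alpha\in H^0(B,\cH^i)$, $i\ge1$, have image in $H^i(F(B)(E,G))$ unramified over $F$. Let $x\in B(\kappa((t)))$, where $\kappa\supset F$.
\begin{itemize}
\item[$(1)$] If $\kappa'\supset\kappa$ and $E_x$ lifts to $G$ over $\kappa'\{t\}$, then $\partial\alpha(x)$ vanishes over $\kappa'$.
\item[$(2)$] Suppose {\rm(E2)} holds for $\Sigma$. If $i<n$, or if $i=n$ and all $c(E_x)$, $c\in\Sigma$, are unramified, then $\partial\alpha(x)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) For some $m$ prime to $p$, the point $x$ lifts to $(E\times W^0)/G$ over $\kappa'((t^{1/m}))$. It extends to a $\kappa'[[t^{1/m}]]$-point of a smooth compactification, on which $\alpha$ is unramified. So $m\,\partial\alpha(x)$ vanishes over $\kappa'$.

(2) Suppose $\partial\alpha(x)\ne0$. By Lemma \ref{l:local} it survives in an $(i-1)$-local field $\kappa'$; for $i=1$ use the algebraic closure. Then $\kappa'\{t\}$ is $n$-local, and all $c(E_x)$ vanish over it. So $E_x$ lifts, contrary to (1).
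\end{proof}

The lemma applies to any discrete valuation of $F(B)$ over $F$: take for $x$ the generic point, viewed over the completion.

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{t:key}]\leavevmode
\step1 We may assume $A=\bigoplus_{j=1}^r\Z/q_j\ne0$. Put $q=\max q_j$ and $d=2nr$. Let $F=\C(x_1,\dots,x_d)$, let $H=\mu_q^d$, and let $E$ be the torsor $(x_1,\dots,x_d)$. For $I=\{i_1<\dots<i_n\}$ put $x_I=(x_{i_1},\dots,x_{i_n})_q$. These classes form a basis of a free $\Z/q$-module $\Lambda\subset H^n(F)$.

Partition $\{1,\dots,d\}$ into blocks $I_1,I_1',\dots,I_r,I_r'$ of size $n$. Let $\pi:\Lambda\to A$ send $x_{I_j}$ and $x_{I'_j}$ to the generator of $\Z/q_j$, and every other $x_I$ to $0$. Then $\ker\pi$ is generated by the $x_I$ with $I$ not a block, the $q_jx_{I_j}$, and the classes
\[
(x_{i_1}/x_{i'_1},\ x_{i_2}x_{i'_2},\ \dots,\ x_{i_n}x_{i'_n})_q,\qquad I_j=\{i_k\},\ I'_j=\{i'_k\}.
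\]
All these are symbols, so they form a set $\Sigma$ of monomial invariants of $H$. Let $G\to H$ split $\Sigma$ exactly. The field $L=F(E,G)$ is stably isomorphic to $\C(G)$.

\step2 The kernel of $\Lambda\to H^n(L)$ contains $\ker\pi$ by (E1). We show equality. Let $\chi$ be a character of $A$. Extend $\chi\pi$ to $H^n(F)$, and let $F'$ be the field given by Lemma \ref{l:local}. By (E2), $E$ lifts over $F'$, so $L$ embeds in a rational extension of $F'$. Hence the kernel lies in $\ker\chi\pi$ for every $\chi$. The image of $\Lambda$ is therefore isomorphic to $A$.

\step3 This image is unramified. Let $v$ be a discrete valuation of $L$. Choose $l$ such that the $p$-adic valuation of $v(x_l)$ is minimal, and integers $c_i$ with $v(x_i)\equiv c_iv(x_l)\pmod q$. Given $j$, one of the blocks $I_j$, $I_j'$ does not contain $l$; call it $I$. The symbol with entries $x_ix_l^{-c_i}$, $i\in I$, is unramified at $v$. It differs from $x_I$ by multiples of classes $x_J$ with $J=(I\setminus\{i\})\cup\{l\}$. Since $n\ge2$, no such $J$ is a block. So the common image of $x_{I_j}$ and $x_{I_j'}$ is unramified at $v$.

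\step4 Let $\beta\in H^i_{\nr}(L/\C)$ with $0<i\le n$. By (E3), it comes from some $\alpha\in H^i(F)$. If $i<n$, Lemma \ref{l:res}(2) gives $\alpha\in H^i_{\nr}(F/\C)=0$.

Let $i=n$. As $E$ extends over the torus $\mathbb G_m^d$, the same lemma gives
\[
\alpha\in H^0(\mathbb G_m^d,\cH^n)=\textstyle\bigwedge^n\Z^d\otimes\Q_p/\Z_p .
\]
Apply it once more to the $F((t))$-point $(x_1,\dots,t^qx_l,\dots,x_d)$, at which $E$ is unramified. It shows that the contraction of $q\alpha$ with the $l$-th coordinate is zero. This holds for all $l$, so $q\alpha=0$ and $\alpha\in\Lambda$.
\end{proof}

We turn to Theorem \ref{t:key}. The next lemma is our source of (E3).

\begin{lemma}\label{l:descent}
Suppose that $Y=Y(E,G)$ is $A$-trivial, and that $E$ lifts over every $p$-special extension of $F$ with $\cd<n$. Then $H^n(F)\to H^n_{\nr}(F(Y)/F)$ is surjective.
\end{lemma}

\begin{proof}\leavevmode
\step1 The conclusion holds for the variety $X$ of Theorem \ref{t:norm}. Indeed, by part (2) of that theorem, the two pull-backs of an unramified class to $X\times X$ agree. So $H^n_{\nr}(F(X)/F)=H^0(\cX,\cH^n)$. The comparison of motivic and \'etale cohomology \cite{Vo} gives an exact sequence
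\[
H^{n+1}_{\et}(\cX,\Z_{(p)}(n-1))\to H^0(\cX,\cH^n)\to H^{n+2}(\cX,\Z_{(p)}(n-1)).
\]
The first group is $H^n(F)$ and the last is zero.

\step2 Every field $K\supset F$ has a $p$-special extension $K_\infty$ with $\cd<n$, reached by a transfinite tower of finite extensions of degree prime to $p$ and function fields of norm varieties of symbols of degree $n$. The group $H^{n-1}(K)$ injects into $H^{n-1}(K_\infty)$. Since $E$ lifts over $K_\infty$, it also injects into $H^{n-1}(K(Y))$.

\step3 Let $\beta\in H^n_{\nr}(F(Y)/F)$. Call $K$ good if $\beta_{K(Y)}$ comes from $H^n(K)$. The field $F_\infty$ is good, because $Y$ is $A$-trivial and has a point there. A union of a chain of fields is good only if a member is. Goodness descends along extensions of degree prime to $p$, by corestriction. So it suffices to descend it from $K(X)$ to $K$.

Suppose $\beta$ comes from $\delta\in H^n(K(X))$. The residue of $\delta$ at a point $x\in X$ of codimension one vanishes over $K(x)(Y)$, so it is zero by Step 2. By Step 1, $\delta$ comes from some $\delta_0\in H^n(K)$. By Theorem \ref{t:norm}(3), $\beta_{K(Y)}-\delta_0$ is a multiple of the symbol of $X$. Thus $K$ is good.
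\end{proof}

Next we construct $p$-groups that play the role of norm varieties. Like Karpenko and Merkurjev \cite[Section 5]{KM}, we obtain $A$-triviality from algebras of degree $p$.

\begin{prop}\label{p:group}
Let $q\ge p$. There is a surjection of finite $p$-groups $P_n\to\mu_q^n$ with the following properties, for every torsor $E=(a_1,\dots,a_n)$ over any field $F$.
\begin{itemize}
\item[$(1)$] On $P_n$-torsors, $(a_1,\dots,a_n)_q$ is a monomial invariant of level $q/p$. In particular, $(a_1,\dots,a_n)_p=0$ if $E$ lifts.
\item[$(2)$] If $F$ is $p$-special and $(a_1,\dots,a_n)_p=0$, then $E$ lifts.
\item[$(3)$] $Y(E,P_n)$ is $A$-trivial.
\end{itemize}
\end{prop}

\begin{proof}
For a $\mu_q$-torsor $d$, write $F_d=F[T]/(T^p-d)$. This algebra is attached to $d$, and so is the $\mu_{q/p}$-torsor $d^{1/p}$ over it.

\step1 Let $n=2$. A $P_2$-torsor consists of $a_1$ and a variable $\xi$ over $F_{a_1}$, and it maps to $(a_1,N\xi)$. The projection formula gives $(a_1,N\xi)_q=\cor(a_1^{1/p},\xi)_{q/p}$. The variety $Y(E,P_2)$ is birational to $\{N\xi=a_2u^q\}\simeq\{N\xi=a_2\}\times\mathbb G_m$. It has a point exactly when $(a_1,a_2)_p=0$, and it is then rational by Hilbert's Theorem 90.

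\step2 Let $n\ge3$ and use induction. Put $a=a_n$ and $\sigma=(a_1,\dots,a_{n-1})_p$. Adjoin variables $d_0,d_1$ over $F$ and a variable $\xi$ over $F_{d_0}$. Define $d_2$ by
\[
a=N(\xi)\,d_1d_2 .
\]
Then adjoin a lift of $(a_1,\dots,a_{n-1})$ to $P_{n-1}$ over each of $F_{d_0},F_{d_1},F_{d_2}$. This defines $P_n$.

With $\xi_0=\xi$, $\xi_1=d_1^{1/p}$ and $\xi_2=d_2^{1/p}$, we have
\[
(a_1,\dots,a_n)_q=\sum_{i=0}^2\cor_{F_{d_i}/F}(a_1,\dots,a_{n-1},\xi_i)_q .
\]
Insert the formula for $P_{n-1}$ and use the projection formula. This proves (1).

Call a triple $(d_0,\xi,d_1)$ over $K\supset F$ \emph{admissible} if $K_{d_0}$, $K_{d_1}$ and $K_{d_2}$ split $\sigma$. By induction, the triple of a lift is admissible, and an admissible triple over a $p$-special field comes from a lift. If $\sigma=0$, every triple is admissible. Otherwise, under the hypothesis of (2), Theorem \ref{t:chain}(1) gives a splitting field $F_d$ of $\sigma$ and $\xi\in F_d$ with $N\xi=a$. Then $(d,\xi,d)$ is admissible. This proves (2).

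\step3 We prepare for (3), using the groups $C(K)$ of $Y(E,P_n)$. The lifts with a given triple are parametrized by a product of Weil restrictions of $A$-trivial varieties, so they all have the same class. An admissible triple over $K$ comes from a lift over a finite extension of degree prime to $p$. Taking the norm of its class and dividing by the degree, we get a well-defined class $[d_0,\xi,d_1]\in C(K)$ of degree one.

These classes commute with field extension. They also commute with specialization at a discrete valuation over $F$ at which the entries are units, because over the completion the torsors are isomorphic to their reductions.

A \emph{rule} on a $K$-variety $V$ will mean a family of maps $V(K')\to C(K')$, for all $K'/K$, commuting with extension and specialization. On a smooth curve, a rule is induced by the correspondence given by its generic value. Hence a rule on an open subset of an affine space is constant on $K$-points, and a rule on a projective variety $V$ induces a homomorphism $\CH_0(V)\to C(K)$.

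If $\sigma_K=0$, all triples are admissible, and they form an open subset of an affine space. So they have the same class, over $K$ and over its extensions. Therefore
\begin{equation}\label{split}
C(K)=\Z_{(p)}\quad\text{if }\sigma_K=0 .
\end{equation}
It remains to show that all admissible triples have the same class when $K$ is $p$-special and $\sigma_K\ne0$.

\step4 Let $D$ be a factor of $\sigma_K$; it is a division algebra. For $\eta\in D^\times$, define $Q_\eta\subset\mathbb P(D)=\mathbb P^{p^2-1}$ by
\[
\Trd(w^i)=\Trd((w\eta)^i)=0\qquad(0<i<p).
\]
The degrees are less than $p$ and their sum is $p(p-1)\le p^2-1$, so Lemma \ref{l:roitman} below applies. If $w\in Q_\eta$ is invertible, then $w$ and $w\eta$ have reduced characteristic polynomials of the form $T^p-c$ with $c\ne0$. The algebras they generate split $D$, and hence $\sigma$.

Suppose $K_{d_0}$ splits $\sigma$ and $N(\xi)\Nrd(\eta)=a$. Send an invertible $w\in Q_\eta$ to $[d_0,\xi,\Nrd(w)^{-1}]$. This does not depend on the scaling of $w$, since a rule on $\mathbb G_m$ is constant. At a non-invertible point $D$ splits, and we take the unique class of degree one given by \eqref{split}. We obtain a rule on $Q_\eta$. By Lemma \ref{l:roitman} it is constant on rational points; call its value $\psi(d_0,\xi,\eta)$.

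This definition makes sense over every extension of $K$, using norms as in Step 3. Since $Q_\eta$ is projective, $\psi$ again commutes with extension and specialization.

If $\eta,\eta'\in D^\times$ have the same reduced norm, then $\eta'=\eta\,g(u)/u$ by Hilbert's Theorem 90, where $u$ lies in a maximal subfield with Galois group $\langle g\rangle$. Letting $u$ vary in that subfield shows that $\psi(d_0,\xi,\eta)$ does not depend on $\eta$. Write $\psi_D(d_0,\xi)$ for it.

Suppose $K_{d_1}$ and $K_{d_2}$ split $D$. They embed in $D$, so there are non-central $z_1,z_2\in D$ with $z_i^p\in K$ and $\Nrd z_i=d_i$. Taking $\eta=z_1z_2$ and $w=z_1^{-1}$, we get
\begin{equation}\label{psi}
[d_0,\xi,d_1]=\psi_D(d_0,\xi).
\end{equation}

\step5 Say that a triple is \emph{inside $D$} if $K_{d_0},K_{d_1},K_{d_2}$ all split $D$. We claim that all triples inside $D$ have the same class $c(D)$.

If there is such a triple, we can fix $\zeta\in D$ with $\Nrd\zeta=a$. Embed $K_{d_0}$ in $D$ as $K[z]$, with $z^p=d_0$. By \eqref{psi}, the class of the triple is $\psi(z^p,\xi,\xi^{-1}\zeta)$. Letting $\xi$ vary, we see that it equals $\psi(z^p,1,\zeta)$. As in Step 4, this function of $z$ extends to a rule on $Q_1$. It is constant by Lemma \ref{l:roitman}.

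The class $c(D)$ does not depend on $D$. Indeed, let $D$ and $D'$ both contain triples. Then $a$ is a norm from maximal subfields $L\subset D$ and $L'\subset D'$. By \eqref{link}, $L$ and $L'$ split a common factor $D''$. If $L=K_d$ and $N\xi=a$, the triple $(d,\xi,d)$ is inside both $D$ and $D''$. So $c(D)=c(D'')$, and likewise $c(D')=c(D'')$.

\step6 Let $(d_0,\xi,d_1)$ be any admissible triple. By \eqref{link}, $K_{d_1}$ and $K_{d_2}$ split a factor $D$. So $b=d_1d_2$ is a reduced norm from $D$, hence a norm from a maximal subfield $K_d$. Write $D=(d,e)_p=(d,eb)_p$. By \eqref{psi},
\[
[d_0,\xi,d_1]=[d_0,\xi,e^{-1}].
\]
Apply Theorem \ref{t:chain}(2) to $\sigma=(d,e,*,\dots,*)_p$ and the field $K_{d_0}$. Since $(d,b)_p=0$, the triple $(d_0,\xi,b_2^{-1})$ is admissible over the function field of the affine space. Its value at $0$ is $(d_0,\xi,e^{-1})$. Its value at $x$ is inside the factor $(d,b_2(x))_p$. The two values have the same class by Step 3. With Step 5, this proves (3).
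\end{proof}

\begin{lemma}[Roitman's argument; cf.\ \cite{Ro}, \cite{CL}]\label{l:roitman}
Let $Q\subset\mathbb P^N_K$ be defined by $r$ forms of positive degrees $d_i<p$, with $\sum d_i\le N$. Then $Q$ has a zero-cycle of degree prime to $p$, and all its $K$-points have the same class in $\CH_0(Q)\otimes\Z_{(p)}$.
\end{lemma}

\begin{proof}
Intersect $[\mathbb P^N]$ with the pseudo-divisors of the forms $f_i$ and with $N-r$ hyperplanes. This gives a class $\theta\in\CH_0(Q)$ of degree $\prod d_i$.

In an affine chart centred at $w\in Q(K)$, write $f_i=f_{i1}+\dots+f_{id_i}$ with $f_{ij}$ homogeneous of degree $j$. Now intersect $[\mathbb P^N]$ with the $f_i$, the $f_{ij}$ for $j<d_i$, and $N-\sum d_i$ hyperplanes. The result has degree $\prod d_i!$ and is supported where all the $f_{ij}$ vanish. That set is a cone with vertex $w$, on which every zero-cycle is equivalent to a multiple of $w$. Hence $\prod d_i!\cdot[w]=\prod(d_i-1)!\cdot\theta$.
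\end{proof}

\begin{lemma}\label{l:linear}
Let $\omega$ be an alternating $n$-linear form on an $\F_p$-vector space. Two $n$-tuples with the same value of $\omega$ can be joined by at most $R=p^{2n^2}$ changes of a single entry, each preserving the value.
\end{lemma}

\begin{proof}
Work in the span of the tuples $a$ and $b$. It contains at most $R$ tuples, so it suffices to join them. If the value is $0$, make the first entry $0$, change the others, and then change the first.

Otherwise we may assume that the value is $1$. Use induction on $n$, the case $n=1$ being trivial. A vector space is not the union of two proper subspaces. So, choosing one entry at a time, we find an $(n-1)$-tuple $c$ with $\omega(c,a_n)=1$ and $\omega(c,b_n)=m\ne0$. By induction, $a$ is joined to $(c,a_n)$, hence to $(c,b_n/m)$. Elementary operations generate $SL_2(\F_p)$, so this tuple is joined to $(c_1/m,c_2,\dots,c_{n-1},b_n)$. By induction, that one is joined to $b$.
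\end{proof}

\begin{proof}[Proof of Theorem \ref{t:key}]\leavevmode
\step1 Let $\Sigma_1,\Sigma_2$ be sets of invariants of $H$. Suppose $G_1\to H$ splits $\Sigma_1$ exactly, and $G_2\to G_1$ splits the pull-back of $\Sigma_2$ exactly. Then $G_2\to H$ splits $\Sigma_1\cup\Sigma_2$ exactly. Only (E3) needs proof. A class in $H^n_{\nr}(F(E,G_2)/F)$ comes from some $\alpha\in H^n(F(E,G_1))$. The classes $c(E)$, $c\in\Sigma_2$, come from $F$, so $\alpha$ is unramified over $F$ by Lemma \ref{l:res}(2). Hence $\alpha$ comes from $F$.

An invariant of level $1$ is zero. By induction on the number of invariants and on the level, it therefore suffices to prove the following. \emph{If $c=\cor_{M/F}(b_1,\dots,b_n)_q$ with $q\ge p$, then some $G\to H$ splits $(q/p)c$ exactly and makes $c$ monomial of level $q/p$.}

\step2 Since $H$ is a $p$-group, there is a tower $F=M_0\subset\dots\subset M_r=M$ of attached algebras with the following property. Over each field factor of $M_{j-1}$, the algebra $M_j$ is either split or a cyclic field extension of degree $p$.

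Put $b^{(r)}=(b_1,\dots,b_n)$. For $j=r,\dots,1$, we form a chain of tuples over $M_j$, starting from $b^{(j)}$. We replace the entries $1,2,\dots,n$ in turn, and go round $R+1$ times, with $R$ as in Lemma \ref{l:linear}. Each new entry is a newly adjoined variable over $M_j$, with one exception. In the last round, the entries $2,\dots,n$ are replaced by new variables $z_2,\dots,z_n$ over $M_{j-1}$. We say that these are of the \emph{second kind}, and all other variables of the \emph{first kind}. The chain ends at a tuple $(y,z_2,\dots,z_n)$, and we put
\[
b^{(j-1)}=(N_{M_j/M_{j-1}}y,\,z_2,\dots,z_n).
\]

The symbols of two consecutive tuples differ by a symbol. Call these differences, together with the symbol of $b^{(0)}$, the \emph{links}. By the projection formula, $c$ is the sum of the corestrictions of the links.

For each link, adjoin a lift of its entries to $P_n$ over the relevant $M_j$. This defines $G$. By Proposition \ref{p:group}(1), $c$ becomes monomial of level $q/p$. In particular, (E1) holds for $(q/p)c$. From now on all symbols are taken at level $p$.

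\step3 We prove (E2). Let $F$ be $n$-local and $(q/p)c(E)=0$. By Proposition \ref{p:group}(2), it suffices to choose the variables so that all links vanish. This is automatic if $\cd F<n$. So assume $\cd F=n$. Then $H^n(L,\Z/p)$ has order $p$ for every finite $L/F$.

Let $L$ be a field factor of $M_{j-1}$, and $L'$ the part of $M_j$ above it. We claim that, for suitable $z_2,\dots,z_n\in L^\times$, the map $y\mapsto(y,z_2,\dots,z_n)_p$ from $L'^\times$ to $H^n(L',\Z/p)$ is onto. This is clear if $L'$ is split.

Let $L'=L(u^{1/p})$ be a field, and let $J$ be the two-dimensional quotient of the module $\F_p[\mathrm{Gal}(L'/L)]$. As $H^n$ is right exact, $H^n(L,J)$ is a quotient of $H^n(L',\Z/p)$ and maps onto $H^n(L,\Z/p)$. The latter map is therefore bijective. So the connecting map $H^{n-1}(L,\Z/p)\to H^n(L,\Z/p)$ is onto. Up to a unit it is cup product with $(u)_p$. Hence some $(u,z_2,\dots,z_n)_p$ is non-zero. It is the corestriction of $(u^{1/p},z_2,\dots,z_n)_p$, and the claim follows.

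Now, for $j=r,\dots,1$, choose $y$ and the $z_i$ so that $(y,z_2,\dots,z_n)$ has the same symbol as $b^{(j)}$. Fill in the chain over each field factor of $M_j$ by Lemma \ref{l:linear}, repeating entries where necessary. All differences vanish, and the last link equals $(q/p)c(E)=0$.

\step4 We prove (E3). Fix $E$ over any field $F$. Split each variable into its components $x\in L^\times$, one for each field factor $L$. They are the coordinates of a torus $T=\prod_xR_{L/F}\mathbb G_m$. Up to stable isomorphism, $F(E,G)$ is the function field over $F(T)$ of a product of Weil restrictions of the varieties of Proposition \ref{p:group}. By Lemma \ref{l:descent}, any $\beta\in H^n_{\nr}(F(E,G)/F)$ comes from some $\alpha\in H^n(F(T))$.

We use the following observation three times. Let $\kappa'\supset F$ be $(n-1)$-local, and suppose that all links are unramified at a $\kappa'\{t\}$-point of $T$. Then they vanish, because the residue fields of $M_j\otimes_F\kappa'\{t\}$ have $\cd<n$. So the torsor at this point lifts to $G$, and Lemma \ref{l:res}(1) applies.

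The links are unramified along the divisors of $T$. By the observation and Lemma \ref{l:local}, $\alpha$ lies in $\mathcal B=H^0(T,\cH^n)$. The operations ``set $x=1$'' are commuting idempotents on $\mathcal B$. They give a decomposition $\mathcal B=\bigoplus_I\mathcal B_I$ over sets $I$ of variables. Here $\mathcal B_I$ consists of the classes that depend only on the variables in $I$ and vanish when one of them is set to $1$.

For each non-initial tuple of a chain over $M_j$ and each field factor $L$ of $M_j$, take the corestriction to $F(T)$ of its symbol over $L(T)$. Let $\mathcal E\subset\mathcal B$ be the span of these classes. Each of them lies in a single $\mathcal B_I$, so $\mathcal E$ is the sum of its components. Each becomes constant over $F(E,G)$: as the links vanish there, it equals a sum of classes $\cor_{L'/F}(b_1,\dots,b_n)_p$ with $L'$ a factor of $M$. It thus suffices to show that $\alpha\in\mathcal E+H^n(F)$.

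Let $x\in L^\times$ be a variable of the first kind. Let $\kappa((t))$ be the completion of $F(T)$ along the prime divisor $N_{L/F}(x)=0$. Over it, each $M_j$ becomes a product of unramified extensions. The variable $x$ is a unit in all factors but one, and that factor is $\kappa((t))$ itself. The same holds for the entry $Ny$ when $x$ is a component of $y$. So each tuple is ramified on at most one factor, and its residue there is the residue of its corestriction, which lies in $\partial\mathcal E$.

Suppose $\partial\alpha\notin\partial\mathcal E$. Lemma \ref{l:local} gives an $(n-1)$-local field $\kappa'\supset\kappa$ in which $\partial\mathcal E$ vanishes and $\partial\alpha$ survives. This contradicts the observation. So $\partial(\alpha-e)=0$ for some $e\in\mathcal E$. By homotopy invariance, $\alpha-e$ does not depend on $x$. Therefore $\alpha_I\in\mathcal E$ whenever $x\in I$.

The sum of the remaining components of $\alpha$ is its restriction to the subtorus $T'$ on which all variables of the first kind equal $1$. On $T'$ every tuple except $b^{(r)}$ has first entry $1$, so all links are constant. By the observation, $\alpha|_{T'}$ is unramified at every discrete valuation of $F(T')$ over $F$. As $T'$ is rational, $\alpha|_{T'}\in H^n(F)$.
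\end{proof}

\section{Further remarks}

To prescribe degrees two and three together, we need groups with a given Brauer group and nothing in degree three. Central extensions of the kind introduced by Saltman \cite{Sa} will serve.

\begin{prop}\label{p:saltman}
For every prime power $q$, there is a group $G$ of order $q^9$ with $\Br_{\nr}(\C(G))\simeq\Z/q$ and $H^3_{\nr}(\C(G),\Q/\Z)=0$.
\end{prop}

\begin{proof}\leavevmode
\step1 In the proof of Theorem \ref{main}, take $n=2$, $A=\Z/q$ and the blocks $\{1,2\}$, $\{3,4\}$. Write $e_{ij}=e_i\wedge e_j\in\bigwedge^2\Z^4$. The five non-zero symbols in $\Sigma$ correspond to decomposable vectors $k_1,\dots,k_5$. They form a basis of the lattice $N$ of vectors whose coefficients at $e_{12}$ and $e_{34}$ have sum zero.

Each $k_i$ gives a map $\mu_q^4\to\mu_q^2$, along which we pull back the Heisenberg group of order $q^3$. Let $G$ be the fibre product of these five central extensions. Let $D_i$ be the symbol algebra of degree $q$ over $F=\C(x_1,\dots,x_4)$ given by $k_i$. Let $X$ be the product of the Severi--Brauer varieties of the $M_2(D_i)$. Then $F(E,G)$ is stably isomorphic to $F(X)$.

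A torsor lifts to $G$ exactly when the five symbols vanish. The Brauer group of a product of Severi--Brauer varieties comes from the base field. So $G$ splits $\Sigma$ exactly, and the proof of Theorem \ref{main} gives $\Br_{\nr}(\C(G))\simeq\Z/q$.

\step2 We show that $H^3(F)\to H^3_{\nr}(F(X)/F)$ is onto. Localize all groups at $p$, and let $X_s$ be $X$ over the algebraic closure. Identify $\Pic X_s$ with $N$, the $i$-th hyperplane class $h_i$ corresponding to $k_i$. Then $\CH^2(X_s)=S^2N$. By \cite[Theorem 1.1]{Ka1} and \cite[Section 5]{Ka2}, there are exact sequences
\begin{gather*}
0\to\CH^2(X)\to H^4_{\et}(X,\Z(2))\to H^3_{\nr}(F(X)/F)\to0,\\
H^3(F)\to H^4_{\et}(X,\Z(2))\to S^2N .
\end{gather*}
Let $\theta\in H^4_{\et}(X,\Z(2))$ have image $f(h_1,\dots,h_5)\in S^2N$. It suffices to show that $f$ comes from $\CH^2(X)$.

Over $\C((x_1))\cdots((x_4))$, the $p$-adic cohomology of $X$ is that of a product of flat projective bundles over the real $4$-torus. The $i$-th one is the projectivization of a topological vector bundle of rank $2q$ with first Chern class $2k_i$. So this cohomology is free over $\bigwedge^*\Z_p^4$ on monomials in the $h_i$. With suitable sign conventions, the line bundle on $X$ that becomes $\mathcal O(qh_i)$ on $X_s$ has class $qh_i+k_i$.

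Since $H^3(F)$ is torsion, $\theta$ has class $f(h+k/q)$, which must be integral. Thus $q$ divides the partial derivatives of $f$, and $q^2$ divides $f(k)\in\bigwedge^4\Z_{(p)}^4=\Z_{(p)}$. Let $\Gamma$ be the span of the elements $h^2/2$, $h\in N$, and define the linear form $\mathrm{Pf}$ on $\Gamma$ by $h^2/2\mapsto(h\wedge h)/2$. The two conditions say that $f=q\gamma$, with $\gamma\in\Gamma$ and $\mathrm{Pf}(\gamma)\equiv0\pmod q$.

We claim that $\ker\mathrm{Pf}$ is the span $\Gamma_0$ of the $h^2/2$ with $h$ isotropic, that is, with $h\wedge h=0$. Use the basis
\[
u_1=e_{13},\quad u_2=-e_{24},\quad u_3=e_{14},\quad u_4=e_{23},\quad u_5=e_{12}-e_{34},
\]
in which $(h\wedge h)/2=t_1t_2+t_3t_4-t_5^2$. Clearly $\Gamma_0$ contains $u_i^2/2$ for $i\le4$, and $u_iu_j$ for $i\in\{1,2\}$, $j\in\{3,4\}$. Both $u_3+u_4+u_5$ and $u_1+u_3+u_4+u_5$ are isotropic, so $u_1u_5\in\Gamma_0$. Likewise $u_iu_5\in\Gamma_0$ for all $i\le4$. It follows that $u_3u_4\equiv-u_5^2/2\equiv u_1u_2$ modulo $\Gamma_0$. So $\Gamma/\Gamma_0$ is generated by $u_1u_2$, and $\mathrm{Pf}(u_1u_2)=1$. This proves the claim.

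Hence $f$ is a combination of $q^2u_1u_2$ and of classes $qh^2/2$ with $h$ isotropic. The first is a product of two divisor classes on $X$. An integral isotropic vector $h$ corresponds to a symbol algebra of degree $q$. So $\mathcal O(h)^{\oplus q}$ descends to $X$, with second Chern class $(q-1)qh^2/2$. Thus $f$ comes from $\CH^2(X)$.

\step3 Let $\beta\in H^3_{\nr}(F(X)/\C)$ come from $\alpha\in H^3(F)$. Consider a prime divisor $g=0$ of $\mathbb G_m^4$, with residue field $\kappa$. By Lemma \ref{l:res}(1), the residue of $\alpha$ there vanishes over the function field of the five Severi--Brauer varieties over $\kappa$. By Amitsur's theorem, it is the image of some $k\in\ker\pi$. The product of $k$ with $\{g\}$ vanishes over $F(X)$. Subtracting such products, we may assume that $\alpha\in\bigwedge^3\Z^4\otimes\Q_p/\Z_p$.

The same argument at the points $(x_1,\dots,t^qx_l,\dots,x_4)$ shows that every contraction of $q\alpha$ lies in $\ker\pi$. For the contraction with the third coordinate, the sum of the coefficients at $e_{12}$ and $e_{34}$ is the coefficient of $q\alpha$ at $e_1\wedge e_2\wedge e_3$. So this coefficient is zero, and by symmetry $q\alpha=0$. Finally, any three indices include one from each block. Thus every $(x_i,x_j,x_l)_q$ vanishes over $F(X)$, and $\beta=0$.
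\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
Let $V$ be a smooth projective model of $\C(G)$. It is unirational, so $H^1(V,\Z)=0$, the group $H^2(V,\Z)$ is free and algebraic, and $\Br V$ is the torsion subgroup of $H^3(V,\Z)$. By Colliot-Th\'el\`ene and Voisin \cite{CTV}, $H^3_{\nr}(\C(V),\Q/\Z)$ is the group of integral Hodge classes of degree four modulo algebraic classes. Both unramified groups are thus finitely generated and torsion, hence finite.

For two such varieties, the K\"unneth formula has no cross term in degree three. In degree four the only cross term is $H^2\otimes H^2$, which is algebraic. So both unramified groups are additive for direct products of finite groups. Now take the product of the groups of Proposition \ref{p:saltman}, one for each primary cyclic factor of $A_2$, and of the groups of Theorem \ref{main} with $n=3$, one for each primary component of $A_3$.
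\end{proof}

\begin{remark}
The group $P_n$ is modelled on the standard norm variety, which parametrizes solutions of $N\xi=a_n$ in \'etale algebras of degree $p$ that split $\sigma$. Translating that construction literally gives wreath products with the symmetric group $S_p$. To stay among $p$-groups we use cyclic algebras, which carry a chosen Galois generator. The extra factors $d_1$ and $d_2$ provide the room needed to pass from one generator to another.
\end{remark}

\begin{remark}
One would like to prescribe $H^i_{\nr}(\C(G),\Q/\Z)\simeq A_i$ for all $2\le i\le m$ at once, for any finite abelian groups $A_i$. Theorem \ref{main} does this when all but the last are zero, after taking a product over the primes. Theorem \ref{pair} does it for $m=3$. In general, a direct product of our groups gives $A_2$ and $A_3$ exactly, but for $i\ge4$ we know only that $A_i$ is a direct summand. We have not determined the degrees above $n$ for the groups of Theorem \ref{main}, and the general question remains open. We also do not know the least order of a group as in Theorem \ref{main} for general $A$.
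\end{remark}

\end{document}
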